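\documentclass[12pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{fullpage}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\sExt}{\mathcal{E}xt}
\newcommand{\sHom}{\mathcal{H}om}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
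\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{A sharp Clifford theorem for space curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine all possible values of the pair $(h^0(L),h^1(L))$, where $L$ is a line bundle on a space curve of degree $d>s(s-1)$ that lies on no surface of degree less than $s$. This is a common generalization of Max Noether's theorem on linear series on plane curves and Halphen's bound for the genus of space curves. The proof rests on an isoperimetric inequality for spaces of functions on a closed point of the plane. As a consequence, we find the largest dimension of a linear series of each degree on complete intersection curves of each type in $\PP^3$, and we show that every special series cut out by the surfaces of a given degree is the unique series of its degree and dimension.
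\end{abstract}

\maketitle

\section{Introduction}

Two basic theorems on projective curves go back to the 1882 memoirs of Halphen and Noether. Halphen \cite{Hal82} found the largest genus of a curve of degree $d>s(s-1)$ in $\PP^3$ that lies on no surface of degree less than $s$; see \cite{GP78} and \cite{Har80} for modern proofs. Noether \cite{Noe82} found the largest dimension of a linear series of given degree on a plane curve; complete proofs appear in \cite{Cil84} and \cite{Hts86}. The problem of joining the two, that is, of bounding all linear series on a space curve in terms of $d$ and $s$, was taken up by Chiantini and Ciliberto \cite{CC99} under the name of a Halphen theory of linear series. Their main result is a sharp lower bound for the degree of a series that does not contain the plane sections.

Our main result solves this problem for every linear series throughout the range of Halphen's theorem. To state it, let $\Sigma\subset\ZZ_{\geq0}$ be the monoid generated by $s-1$ and $s$. For $q\in\ZZ$ set
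\[
\lambda(q)=\#\{x\in\Sigma\mid x\leq q\},\qquad \varphi(q)=\lambda(q)-\lambda(q-d),
\]
and define
\begin{equation}\label{eq:AB}
A(q)=\sum_{j\leq0}\varphi(q+sj),\qquad B(q)=\sum_{j\geq1}\big(d-\varphi(q+sj)\big).
\end{equation}
Both sums are finite. We work over an algebraically closed field of characteristic $0$.

\begin{theorem}\label{theo:main}
Let $s\geq1$ and $d>s(s-1)$. For non-negative integers $x,y$, the following are equivalent.
\begin{enumerate}
\item There is an integral curve $C\subset\PP^3$ of degree $d$, lying on no surface of degree less than $s$, and a rank one torsion-free sheaf $L$ on $C$ with $h^0(L)=x$ and $h^1(L)=y$.
\item There is such a pair $(C,L)$ with $C$ smooth.
\item There is an integer $q$ with $x\leq A(q)$ and $y\leq B(q)$.
\end{enumerate}
Moreover, a single smooth curve realizes all of these pairs $(x,y)$.
\end{theorem}

The case $s=1$ contains Noether's theorem, and the case $L=\OO_C$ is Halphen's bound, in the form $p_a(C)\leq B(0)$. We are not aware of an earlier complete answer for any $s\geq3$. We do not address the range $d\leq s(s-1)$, where already the genus behaves differently.

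As in Castelnuovo's method, we filter the sections of $L$ by their order of vanishing along a generic plane. The new ingredient is an optimal estimate for the growth from one graded piece to the next. We prove it by placing the linear syzygies of a graded piece, and those of its annihilator, in a dual pair of vector bundles on the plane. The two spaces of syzygies turn out to be orthogonal. If the growth is slow, this forces one of the two spaces of functions to come from a sheaf of small degree on the whole plane.

In the remainder of the introduction we discuss:
\begin{itemize}
\item Noether's theorem for complete intersections,
\item gonality sequences of space curves, and
\item the growth estimate, which may be of independent interest.
\end{itemize}

\subsection{Complete intersections}

Linear series of small dimension on a smooth complete intersection in $\PP^3$ are well understood. Lazarsfeld \cite{Laz97} bounded the gonality from below, and Basili \cite{Bas96} computed the gonality and the Clifford index; see also \cite{HS11} and \cite{HLU20}. Ciliberto and Lazarsfeld \cite{CL84} proved uniqueness theorems for the series cut out by surfaces of small degree. Theorem \ref{theo:main} treats series of every dimension.

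\begin{theorem}\label{theo:introci}
Let $C\subset\PP^3$ be an integral complete intersection of surfaces of degrees $a\leq b$, and define $A$ using $s=a$ and $d=ab$. Let $L$ be a rank one torsion-free sheaf of degree $m$ on $C$ and set $q=\lceil m/b\rceil$. Then
\[
h^0(L)\leq\max\{A(q-1),\ A(q)-(qb-m)\}.
\]
There is a smooth complete intersection of type $(a,b)$ on which this bound is attained for every $m$.
\end{theorem}

When $ab$ divides $m$, the bound is attained on every complete intersection, and in the special range it is attained only once.

\begin{theorem}\label{theo:introunique}
Let $C\subset\PP^3$ be an integral complete intersection of type $(a,b)$ and let $0\leq k\leq a+b-4$. Suppose that $L$ is a rank one torsion-free sheaf on $C$ with
\[
\deg L\leq kab\qquad\text{and}\qquad h^0(L)\geq h^0(\OO_C(k)).
\]
Then $L\cong\OO_C(k)$.
\end{theorem}

\subsection{Gonality sequences}

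For a smooth curve $C$ and $r\geq1$, let $d_r(C)$ be the least degree of a line bundle with at least $r+1$ independent sections. This is the gonality sequence of $C$ (see e.g.~\cite{LM12}). Noether's theorem computes it for plane curves. For space curves we obtain the optimal lower bound for every term.

\begin{corollary}\label{coro:gonality}
Let $C\subset\PP^3$ be a smooth curve of genus $g$ and degree $d>s(s-1)$ that lies on no surface of degree less than $s$. Let $q_r$ be the least integer with $A(q_r)>r$. Then
\[
d_r(C)\geq g+r-B(q_r).
\]
For each such $d$ and $s$ there is a curve for which equality holds for all $r\geq1$.
\end{corollary}

Corollary \ref{coro:exactterms} computes many terms of the sequence on every smooth complete intersection.

\subsection{An isoperimetric inequality}

The generic plane section of an integral curve is a single closed point of a plane over a function field. Our growth estimate applies to any closed point.

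\begin{theorem}\label{theo:iso}
Let $F$ be an infinite field and let $V=H^0(\PP^2_F,\OO(1))$. Let $\Gamma\subset\PP^2_F$ be a reduced closed point of degree $d$ that lies on no curve of degree less than $s$. For an $F$-subspace $W\subset H^0(\OO_\Gamma)$, let $VW\subset H^0(\OO_\Gamma(1))$ be the span of all products and set
\[
w=\dim W,\qquad \delta=\dim VW-\dim W,\qquad u=d-\dim VW.
\]
Then either $\delta\geq s$ or $\min\{w,u\}\leq\binom{\delta}{2}$.
\end{theorem}

One should think of $\delta$ as the perimeter of $W$: a region with short perimeter either has small area or has a complement of small area. The cases $\delta\leq2$ are closely related to the analogues for field extensions of the theorems of Kneser \cite{HLX02} and Vosper \cite{BSZ17}. When $W$ is spanned by the forms of a fixed degree, the estimate reflects the connectedness of the numerical character proved in \cite{GP78}. The point of Theorem \ref{theo:iso} is that $W$ is arbitrary.

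\section{Preliminaries}

Except in Sections \ref{sect:sheaves} and \ref{sect:iso}, the ground field $\mathbb{K}$ is algebraically closed of characteristic $0$. A space curve is an integral closed subscheme of $\PP^3$ of dimension $1$. The degree of a rank one torsion-free sheaf $L$ on a space curve $C$ is $\chi(L)-\chi(\OO_C)$.

\subsection{Generic plane sections}\label{sect:generic}

Let $C$ be a space curve of degree $d$. Let $F$ be the function field of the dual projective space and let $\PP^2_F\subset\PP^3_F$ be the generic plane. The \textit{generic plane section} of $C$ is $\Gamma=C_F\cap\PP^2_F$. It is the generic fiber of the incidence variety of pairs $(x,\Pi)$ with $x\in C\cap\Pi$ over the space of planes. This incidence variety is a $\PP^2$-bundle over $C$, so it is integral. Thus $\Gamma$ is a reduced closed point of degree $d$, and it lies over the generic point of $C$.

We use Laudal's lemma in the form proved by Gruson and Peskine.

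\begin{theorem}[\cite{Lau78}, \cite{GP82}]\label{theo:laudal}
Let $C$ be a space curve of degree $d$. If the generic plane section of $C$ lies on a curve of degree $\sigma$ and $d>\sigma^2+1$, then $C$ lies on a surface of degree $\sigma$.
\end{theorem}

\begin{notation}\label{nota:slices}
Let $L$ be a rank one torsion-free sheaf on $C$. Since $L$ is invertible at the generic point of $C$, we may fix an isomorphism $L_F|_\Gamma\cong\OO_\Gamma$. We obtain exact sequences
\[
0\to L_F(j-1)\to L_F(j)\to\OO_\Gamma(j)\to0.
\]
We let $W_j\subset H^0(\OO_\Gamma(j))$ be the image of $H^0(L_F(j))$ and set $h_L(j)=\dim_FW_j$. Note that $VW_j\subset W_{j+1}$, where $V=H^0(\PP^2_F,\OO(1))$.
\end{notation}

The long exact sequences give
\[
h_L(j)=h^0(L(j))-h^0(L(j-1)),\qquad d-h_L(j)=h^1(L(j-1))-h^1(L(j)).
\]
Since $h^0(L(j))=0$ for $j\ll0$ and $h^1(L(j))=0$ for $j\gg0$, we have
\begin{equation}\label{eq:sums}
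h^0(L)=\sum_{j\leq0}h_L(j),\qquad h^1(L)=\sum_{j\geq1}\big(d-h_L(j)\big).
\end{equation}

\subsection{Sheaves on the plane}\label{sect:sheaves}

Let $F$ be an infinite field. We regard the first Chern class of a coherent sheaf on $\PP^2_F$ as an integer.

\begin{lemma}\label{lemm:sections}
Let $\cF$ be a torsion-free coherent sheaf on $\PP^2_F$ that is generically generated by global sections. Then $c_1(\cF)\geq0$ and
\[
h^0(\cF)\leq\binom{c_1(\cF)+2\rk(\cF)}{2}.
\]
\end{lemma}

\begin{proof}
For a general line $\ell$, the restriction $\cF|_\ell$ is locally free and generically generated by global sections. Thus $\cF|_\ell\cong\bigoplus_i\OO_\ell(a_i)$ with $a_i\geq0$ and $\sum a_i=c_1(\cF)$. Since $h^0(\cF(-j))=0$ for $j\gg0$, the restriction sequences give
\[
h^0(\cF)\leq\sum_{j\geq0}h^0(\cF(-j)|_\ell)=\sum_i\binom{a_i+2}{2}\leq\binom{\sum_i(a_i+2)}{2}.\qedhere
\]
\end{proof}

\section{The isoperimetric inequality}\label{sect:iso}

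In this section we prove Theorem \ref{theo:iso}, keeping its notation. All sheaves are on $\PP^2_F$, and we write $\cF^\dagger=\sHom(\cF,\OO(-4))$. Multiplication by a linear form that does not vanish at $\Gamma$ is injective on $H^0(\OO_\Gamma)$, so $\delta\geq0$. The theorem is trivial if $w=0$ or $u=0$, so we assume that $w,u\geq1$.

\begin{example}
Suppose that $2\leq\delta<s$, and identify $\OO_\Gamma(\delta-2)$ with $\OO_\Gamma$. The forms of degree $\delta-2$ give a subspace $W$ with $\dim W=\binom{\delta}{2}$ and $\dim VW=\binom{\delta}{2}+\delta$. Thus the binomial coefficient in Theorem \ref{theo:iso} is optimal. The irreducibility of $\Gamma$ is also essential: on a reducible scheme, the functions supported on one connected component have $\delta=0$.
\end{example}

\subsection{Dual resolutions}

The following definition describes our main construction. It combines the kernel sheaves familiar from \cite{Laz86} with the Serre construction as used in the study of the Cayley--Bacharach property (see \cite{GH78}, \cite{Laz97}).

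\begin{definition}\label{defi:dual}
Let $W$ and $U$ be finite-dimensional $F$-vector spaces. A \textit{dual pair of resolutions} for $(W,U)$ consists of a vector bundle $\cE$ and exact sequences
\begin{align*}
0\to U^*\otimes\OO(-4)\xrightarrow{\ \iota\ }\cE&\xrightarrow{\ \pi\ }W\otimes\OO\to\cG\to0,\\
0\to W^*\otimes\OO(-4)\xrightarrow{\ \pi^\dagger\ }\cE^\dagger&\xrightarrow{\ \iota^\dagger\ }U\otimes\OO\to\cG'\to0,
\end{align*}
such that $\cG$ and $\cG'$ are isomorphic to $\OO_\Gamma$ and the maps $W\to H^0(\cG)$ and $U\to H^0(\cG')$ are injective.
\end{definition}

The definition is symmetric under the exchange of $(W,\cE)$ with $(U,\cE^\dagger)$. It implies that $H^0(\cE)=H^0(\cE^\dagger)=0$.

\begin{lemma}\label{lemm:construction}
Let $W$ be as in Theorem \ref{theo:iso} and let $U\subset H^0(\OO_\Gamma(1))^*$ be the annihilator of $VW$, so that $\dim U=u$. There is a dual pair of resolutions for $(W,U)$ with
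\[
h^0(\cE(1))\geq2w-\delta\qquad\text{and}\qquad h^0(\cE^\dagger(1))\geq2u-\delta.
\]
\end{lemma}

\begin{proof}
Set $\cG=\OO_\Gamma$ and $\cG'=\sExt^2(\OO_\Gamma,\OO(-4))$. The local ring of $\PP^2_F$ at $\Gamma$ is regular of dimension $2$, so $\cG'\cong\OO_\Gamma$ and the other $\sExt$ sheaves vanish. Serre duality gives identifications
\[
H^0(\cG')=\Ext^2(\cG,\OO(-4))=H^0(\cG(1))^*,\qquad H^0(\cG'(1))=H^0(\cG)^*,
\]
which are compatible with multiplication by $V$. We regard $U$ as a subspace of $H^0(\cG')$. Since $\Gamma$ is the spectrum of a field and $W,U$ are non-zero, the evaluation maps $W\otimes\OO\to\cG$ and $U\otimes\OO\to\cG'$ are surjective. Let $\cK$ and $\cK'$ be their kernels.

As $H^1(\OO(-4))=0$, we have an exact sequence
\[
0\to\Ext^1(\cK,\OO(-4))\to\Ext^2(\cG,\OO(-4))\to\Ext^2(W\otimes\OO,\OO(-4)).
\]
The last map is the transpose of the multiplication $V\otimes W\to H^0(\cG(1))$. Hence $\Ext^1(\cK,\OO(-4))=U$. Let
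\begin{equation}\label{eq:universal}
0\to U^*\otimes\OO(-4)\to\cE\to\cK\to0
\end{equation}
be the universal extension. We have $\cK^\dagger=W^*\otimes\OO(-4)$ and $\sExt^1(\cK,\OO(-4))=\cG'$. Dualizing \eqref{eq:universal} therefore yields
\[
0\to W^*\otimes\OO(-4)\to\cE^\dagger\to U\otimes\OO\to\cG'\to\sExt^1(\cE,\OO(-4))\to0.
\]
The connecting map sends an element of $U$ to its local extension class, so up to sign it is the evaluation map. It is surjective, and thus $\sExt^1(\cE,\OO(-4))=0$. A torsion-free sheaf on a smooth surface with this property is locally free. We have constructed a dual pair of resolutions.

Since $H^0(\OO(-3))=H^1(\OO(-3))=0$, we find
\begin{align*}
h^0(\cE(1))&=h^0(\cK(1))=3w-\dim VW=2w-\delta,\\
h^0(\cE^\dagger(1))&=h^0(\cK'(1))=3u-\dim VU.
\end{align*}
Finally, $VU\subset H^0(\cG)^*$ annihilates $W$, so $\dim VU\leq d-w=u+\delta$.
\end{proof}

\subsection{Linear syzygies}

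The sections of $\cE(1)$ are the linear syzygies of $W$. The next result shows that if there are many of them, but they generate a subsheaf of small rank, then $W$ or $U$ is small.

\begin{proposition}\label{prop:lifting}
Consider a dual pair of resolutions for spaces $W,U$ of dimensions $w,u$. Let $\cI\subset\cE$ be the image of the evaluation map $H^0(\cE(1))\otimes\OO(-1)\to\cE$. Suppose that $\rk(\cI)\leq w$ and that $h^0(\cE(1))\geq2w-\delta$ for an integer $0\leq\delta<s$. Then $\min\{w,u\}\leq\binom{\delta}{2}$.
\end{proposition}

\begin{proof}
Define $\cA$ and $\cQ$ by the exact sequence
\begin{equation}\label{eq:AQ}
0\to\cA\to\cI\xrightarrow{\ \pi\ }W\otimes\OO\to\cQ\to0
\end{equation}
and set $\cN=\cA^\dagger$. The sheaf $\cA$ is a subsheaf of $U^*\otimes\OO(-4)$, so there is a generically surjective map $U\otimes\OO\to\cN$. Let $\cT$ be the torsion subsheaf of $\cQ$. By Lemma \ref{lemm:sections} we have $c_1(\cN)\geq0$ and $c_1(\cQ/\cT)\geq0$. Since $\cT$ is torsion, we also have $c_1(\cT)\geq0$.

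\textbf{Step 1:} We claim that
\begin{equation}\label{eq:budget}
c_1(\cT)+\big(c_1(\cQ/\cT)+2\rk(\cQ/\cT)\big)+\big(c_1(\cN)+2\rk(\cN)\big)\leq\delta.
\end{equation}
For a general line $\ell$, the restriction $\cI(1)|_\ell$ is a globally generated vector bundle of degree $c_1(\cI)+\rk(\cI)$. Since $H^0(\cI)\subset H^0(\cE)=0$, we get
\[
2w-\delta\leq h^0(\cE(1))=h^0(\cI(1))\leq h^0(\cI(1)|_\ell)=c_1(\cI)+2\rk(\cI).
\]
On the other hand, \eqref{eq:AQ} and the equality $c_1(\cA)=-c_1(\cN)-4\rk(\cN)$ show that
\[
\rk(\cI)=w+\rk(\cN)-\rk(\cQ),\qquad c_1(\cI)=-c_1(\cN)-4\rk(\cN)-c_1(\cQ).
\]
Substituting these expressions gives \eqref{eq:budget}.

All three terms on the left of \eqref{eq:budget} are non-negative. Lemma \ref{lemm:sections} now shows that $h^0(\cQ/\cT)$ and $h^0(\cN)$ are both at most $\binom{\delta}{2}$. It suffices to prove that one of the maps
\[
W\to H^0(\cQ/\cT),\qquad U\to H^0(\cN)
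\]
is injective.

\textbf{Step 2:} The map $W\otimes\OO\to\cG$ factors through $\cQ$. Suppose first that $\cT$ maps to zero in $\cG$. Then the injection $W\to H^0(\cG)$ factors through $H^0(\cQ/\cT)$, and we are done.

\textbf{Step 3:} Suppose instead that $\cT$ has non-zero image in $\cG$. Let $(R,\mathfrak{m})$ be the local ring of $\PP^2_F$ at $\Gamma$. Each curve in the support of $\cT$ has degree at most $c_1(\cT)\leq\delta<s$, so it does not contain $\Gamma$. Thus the stalk $\cT_\Gamma$ has finite length. It follows that there is an element $z\in W\otimes R$ with non-zero image in $\cG_\Gamma$, and a power $\mathfrak{a}$ of $\mathfrak{m}$, such that $\mathfrak{a}z\subset\pi(\cI)_\Gamma$.

Set $\cK=\pi(\cE)$. Multiplication by $z$ defines a map of short exact sequences
\[
\begin{array}{ccccccccc}
0&\to&\mathfrak{a}&\to&R&\to&R/\mathfrak{a}&\to&0\\
&&\downarrow&&\downarrow&&\downarrow&&\\
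0&\to&\cK_\Gamma&\to&W\otimes R&\to&\cG_\Gamma&\to&0.
\end{array}
\]
The right vertical map is surjective because $\cG_\Gamma$ is a simple module. Its kernel $M$ has finite length, so $\Ext^1_R(M,R)=0$. Hence $\Ext^2_R(\cG_\Gamma,R)\to\Ext^2_R(R/\mathfrak{a},R)$ is injective. Equivalently, the pullback
\begin{equation}\label{eq:pullback}
\Ext^1_R(\cK_\Gamma,R)\to\Ext^1_R(\mathfrak{a},R)
\end{equation}
is injective.

Now let $\eta\in U$ have zero image in $H^0(\cN)$. This means that the corresponding map $\eta:U^*\otimes\OO(-4)\to\OO(-4)$ vanishes on $\cA$. Since $\cE$ is locally free, we have $\cG'=\sExt^1(\cK,\OO(-4))$, and the image of $\eta$ in $H^0(\cG')$ is the local class of the pushout along $\eta$ of
\[
0\to U^*\otimes\OO(-4)\to\cE\to\cK\to0.
\]
The restriction of this class to $\pi(\cI)\subset\cK$ is the pushout of $0\to\cA\to\cI\to\pi(\cI)\to0$ along $\eta|_\cA=0$, so it vanishes. The map $\mathfrak{a}\to\cK_\Gamma$ factors through $\pi(\cI)_\Gamma$. After trivializing $\OO(-4)$ near $\Gamma$, the injectivity of \eqref{eq:pullback} shows that $\eta$ has zero image in $H^0(\cG')$. By Definition \ref{defi:dual} we conclude that $\eta=0$. Thus $U\to H^0(\cN)$ is injective.
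\end{proof}

\subsection{Proof of Theorem \ref{theo:iso}}

It remains to verify the hypothesis on the rank for one of the two resolutions.

\begin{proof}[Proof of Theorem \ref{theo:iso}]
Assume that $\delta<s$, and consider the dual pair of resolutions from Lemma \ref{lemm:construction}. Let $\cI\subset\cE$ and $\cJ\subset\cE^\dagger$ be the images of $H^0(\cE(1))\otimes\OO(-1)$ and $H^0(\cE^\dagger(1))\otimes\OO(-1)$. A section of $\cE(1)$ and a section of $\cE^\dagger(1)$ pair to a section of $\OO(-2)$, which must vanish. Thus $\cI$ and $\cJ$ are orthogonal under the perfect pairing $\cE\otimes\cE^\dagger\to\OO(-4)$, and so
\[
\rk(\cI)+\rk(\cJ)\leq\rk(\cE)=w+u.
\]
If $\rk(\cI)\leq w$, we apply Proposition \ref{prop:lifting}. Otherwise $\rk(\cJ)\leq u$, and we apply the same proposition after exchanging $(W,\cE)$ with $(U,\cE^\dagger)$.
\end{proof}

\section{Linear series on space curves}

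Throughout this section we fix $s\geq1$ and $d>s(s-1)$. The upper bound in Theorem \ref{theo:main} is a consequence of the following statement.

\begin{theorem}\label{theo:upperbound}
Let $C$ be a space curve of degree $d$ that lies on no surface of degree less than $s$. Let $L$ be a rank one torsion-free sheaf on $C$ and let $q$ be an integer with $h^0(L)>A(q-1)$. Then $h_L(j)\geq\varphi(q+sj)$ for all $j\geq1$. In particular, $h^1(L)\leq B(q)$.
\end{theorem}

We first prove this theorem and then construct a curve on which it is sharp for every $q$.

\subsection{The monoid $\Sigma$}

Every integer has a unique expression
\begin{equation}\label{eq:expression}
i(s-1)+ns\qquad\text{with }0\leq i\leq s-1\text{ and }n\in\ZZ,
\end{equation}
and it belongs to $\Sigma$ if and only if $n\geq0$. Any $s$ consecutive integers have distinct values of $i$. Since $d-1\geq s(s-1)$, every integer that is at least $d-1$ belongs to $\Sigma$. It follows that
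\[
\Omega=\Sigma\setminus(d-1+\Sigma)
\]
has exactly $d-1$ elements. For $p\in\ZZ$ set
\[
\psi(p)=1+\#\{x\in\Omega\mid x<p\}=1+\lambda(p-1)-\lambda(p-d).
\]
The function $\lambda$ increases in steps of $0$ or $1$, so
\begin{equation}\label{eq:sandwich}
\varphi(p)\leq\psi(p)\leq\varphi(p-1)+1.
\end{equation}

\begin{lemma}\label{lemm:window}
Let $\delta\geq0$ and suppose that the interval $[p,p+s-1]$ contains more than $\delta$ elements of $\Omega$. Then $\delta<s$, and $\Omega$ has at least $\binom{\delta}{2}$ elements on each side of this interval.
\end{lemma}

\begin{proof}
The inequality $\delta<s$ is clear. Let $P$ be the set of pairs $(i,n)$ of non-negative integers with $i+n\leq\delta-2$. It has $\binom{\delta}{2}$ elements.

The interval contains $\delta+1$ elements of $\Sigma$. In the notation of \eqref{eq:expression}, one of them has $i\geq\delta$. Thus $p+s-1\geq\delta(s-1)$, that is, $p\geq(\delta-1)(s-1)$. For $(i,n)\in P$ the integers $i(s-1)+ns$ are distinct elements of $\Sigma$, and they satisfy
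\[
i(s-1)+ns\leq(\delta-2)s<(\delta-1)(s-1)\leq\min\{p,d-1\}.
\]
So they belong to $\Omega$ and lie to the left of the interval.

Similarly, the translate of the interval by $-(d-1)$ contains $\delta+1$ integers outside $\Sigma$. One of them has $i\leq s-1-\delta$ and $n\leq-1$. Thus
\[
p+s\leq d-1+(s-1-\delta)(s-1).
\]
For $(i,n)\in P$ the integers $v=(s-1-i)(s-1)-(n+1)s$ are distinct and lie outside $\Sigma$, and they satisfy
\[
v\geq(s-1)^2-(\delta-1)s>(s-1-\delta)(s-1)\geq0.
\]
So the integers $d-1+v$ belong to $\Omega$ and lie to the right of the interval.
\end{proof}

\subsection{Proof of Theorem \ref{theo:upperbound}}

We compare the function $h_L$ with $\psi$, one step at a time.

\begin{proof}[Proof of Theorem \ref{theo:upperbound}]
The generic plane section $\Gamma$ lies on no curve of degree less than $s$. This is vacuous if $s=1$. If $s\geq2$, then $d>(s-1)^2+1$ and it follows from Theorem \ref{theo:laudal}.

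We claim that for all integers $j$ and $p$,
\begin{equation}\label{eq:propagate}
h_L(j)\geq\psi(p)\quad\Longrightarrow\quad h_L(j+1)\geq\psi(p+s).
\end{equation}
Using Notation \ref{nota:slices}, choose a subspace $W\subset W_j$ of dimension $\psi(p)$. Identify $\OO_\Gamma(j)$ with $\OO_\Gamma$ and define $w,\delta,u$ as in Theorem \ref{theo:iso}. If \eqref{eq:propagate} fails, then $\dim VW<\psi(p+s)$. Hence
\[
\delta<\psi(p+s)-\psi(p)=\#\big(\Omega\cap[p,p+s-1]\big).
\]
Lemma \ref{lemm:window} shows that $\delta<s$ and that
\begin{align*}
w&=1+\#\{x\in\Omega\mid x<p\}>\binom{\delta}{2},\\
u&>d-\psi(p+s)=\#\{x\in\Omega\mid x\geq p+s\}\geq\binom{\delta}{2}.
\end{align*}
This contradicts Theorem \ref{theo:iso} and proves the claim.

Since $h^0(L)>A(q-1)$, a comparison of \eqref{eq:sums} with \eqref{eq:AB} gives an index $j_0\leq0$ with $h_L(j_0)\geq\varphi(q+sj_0-1)+1$. By \eqref{eq:sandwich} we have $h_L(j_0)\geq\psi(q+sj_0)$. Applying \eqref{eq:propagate} repeatedly and then \eqref{eq:sandwich}, we obtain
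\[
h_L(j)\geq\psi(q+sj)\geq\varphi(q+sj)\qquad\text{for all }j\geq j_0.
\]
The bound on $h^1(L)$ now follows from \eqref{eq:sums}.
\end{proof}

\subsection{Extremal curves}

The extremal curves are Halphen's curves of maximal genus, which are linked to plane curves. We choose them on a surface with many lines.

\begin{proposition}\label{prop:extremal}
There is a smooth space curve $C_{d,s}$ of degree $d$, lying on no surface of degree less than $s$, which carries line bundles $L_q$ for $q\in\ZZ$ with
\[
h^0(L_q)=A(q),\qquad h^1(L_q)=B(q),\qquad L_{sk}\cong\OO_{C_{d,s}}(k).
\]
If $d=sb$ for an integer $b$, then $C_{d,s}$ is a complete intersection of type $(s,b)$ and $\deg L_q=qb$.
\end{proposition}

\begin{proof}
Let $S\subset\PP^3$ be the smooth surface $x_0^s-x_1^s=x_2^s-x_3^s$ and let $H$ be its hyperplane class. The plane $x_2=x_3$ cuts $S$ in $s$ distinct lines $\ell_1,\ldots,\ell_s$. Reading the indices of the lines modulo $s$, define divisors $D_q$ for $q\in\ZZ$ by $D_0=0$ and $D_q-D_{q-1}=\ell_q$. Then $H\cdot D_q=q$ and $D_{q+s}\sim D_q+H$. Every difference $D_q-D_{q'}$ is linearly equivalent to a divisor $mH-Y$, where $Y$ is a sum of $r$ distinct lines $\ell_i$ with $0\leq r<s$ and $ms-r=q-q'$.

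Set $\Lambda(q)=\sum_{j\leq0}\lambda(q+sj)$. We claim that for every $m\in\ZZ$ and every such $Y$,
\begin{equation}\label{eq:surface}
h^0(S,mH-Y)=\Lambda(ms-r),\qquad h^1(S,mH-Y)=0.
\end{equation}
Let $\cI_Y$ be the ideal sheaf of $Y$ in $\PP^3$ and consider the sequence
\[
0\to\OO_{\PP^3}(m-s)\to\cI_Y(m)\to\OO_S(mH-Y)\to0.
\]
The curve $Y$ is either empty or a complete intersection of type $(1,r)$. This gives the vanishing of $h^1$, together with the formula
\[
\sum_mh^0(S,mH-Y)\,t^m=\frac{t+t^r-t^{r+1}-t^s}{(1-t)^4}.
\]
On the other hand, \eqref{eq:expression} shows that $\lambda(ms-r)=\sum_{i=0}^{s-1}\max\{m-c_i+1,0\}$, where $c_i=\lceil(i(s-1)+r)/s\rceil$. We have $c_i=i+1$ for $i<r$ and $c_i=i$ for $i\geq r$. Therefore
\[
\sum_m\Lambda(ms-r)\,t^m=\frac{\sum_it^{c_i}}{(1-t)^3}=\frac{t-t^{r+1}+t^r-t^s}{(1-t)^4},
\]
which proves \eqref{eq:surface}.

Write $D_d\sim mH-Y$ as above. Since $d>s(s-1)$, we have $m\geq s>r$. The sheaf $\cI_Y(r)$ is globally generated, so $D_d\sim(m-r)H+(rH-Y)$ is very ample. Let $C=C_{d,s}$ be a general member of $|D_d|$. It is smooth and connected of degree $d$. A surface of degree less than $s$ meets $S$ in a curve of degree at most $s(s-1)<d$, so it cannot contain $C$.

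Set $L_q=\OO_C(D_q)$. The restriction sequence and \eqref{eq:surface} give
\[
h^0(L_q)=h^0(S,D_q)-h^0(S,D_q-D_d)=\Lambda(q)-\Lambda(q-d)=A(q).
\]
Since $L_q(j)\cong L_{q+sj}$, it follows that $h_{L_q}(j)=\varphi(q+sj)$. Thus $h^1(L_q)=B(q)$ by \eqref{eq:sums}. Finally, if $d=sb$ then $D_d\sim bH$. In this case $C$ is cut out on $S$ by a surface of degree $b$, and $\deg L_q=bH\cdot D_q=qb$.
\end{proof}

\subsection{Proof of Theorem \ref{theo:main}}

We can now combine the two halves of the argument.

\begin{proof}[Proof of Theorem \ref{theo:main}]
(2) $\implies$ (1): This is immediate.

(1) $\implies$ (3): We have $\varphi(q)=0$ for $q<0$ and $\varphi(q)=d$ for $q\gg0$. Thus $A(q)=0$ for $q<0$, while $A(q)\to\infty$ as $q\to\infty$ and $B(q)\to\infty$ as $q\to-\infty$. If $x=0$, any sufficiently negative $q$ works. If $x\geq1$, let $q$ be the least integer with $x\leq A(q)$. Then $x>A(q-1)$, so $y\leq B(q)$ by Theorem \ref{theo:upperbound}.

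(3) $\implies$ (2): Start with the line bundle $L_q$ on the curve $C_{d,s}$ of Proposition \ref{prop:extremal}. As long as $h^0$ is positive, subtracting a general point lowers $h^0$ by one and preserves $h^1$. By Serre duality, as long as $h^1$ is positive, adding a general point lowers $h^1$ by one and preserves $h^0$. In this way we reach every pair $(x,y)$ with $0\leq x\leq A(q)$ and $0\leq y\leq B(q)$. Since the curve does not depend on $q$, this also proves the last statement.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro:gonality}]
Suppose that $h^0(L)\geq r+1$. Since $A(q_r-1)\leq r$, Theorem \ref{theo:upperbound} gives $h^1(L)\leq B(q_r)$. By Riemann--Roch,
\[
\deg L=h^0(L)-h^1(L)+g-1\geq g+r-B(q_r).
\]
The curve $C_{d,s}$ carries a line bundle with $h^0=r+1$ and $h^1=B(q_r)$, so equality holds on this curve.
\end{proof}

\section{Complete intersections}

In this section $C$ is an integral complete intersection of type $(a,b)$ with $a\leq b$, and we take $s=a$ and $d=ab$. Then $d>s(s-1)$ and $C$ lies on no surface of degree less than $s$, so Theorem \ref{theo:upperbound} applies. By the Koszul resolution, the numbers $h^i(\OO_C(k))$ depend only on $a,b,k$. We may therefore compute them on the curve $C_{ab,a}$ of Proposition \ref{prop:extremal}. This gives
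\begin{equation}\label{eq:cinumbers}
h^0(\OO_C(k))=A(ka),\qquad h^1(\OO_C(k))=B(ka),\qquad A(q)-B(q)=qb+\chi(\OO_C).
\end{equation}

\begin{proof}[Proof of Theorem \ref{theo:introci}]
Suppose that $h^0(L)>A(q-1)$. By Theorem \ref{theo:upperbound} and \eqref{eq:cinumbers},
\[
h^0(L)=m+\chi(\OO_C)+h^1(L)\leq m+\chi(\OO_C)+B(q)=A(q)-(qb-m).
\]
This proves the bound. On $C_{ab,a}$, adding $m-(q-1)b$ points to $L_{q-1}$ gives a line bundle of degree $m$ with $h^0\geq A(q-1)$. Subtracting $qb-m$ points from $L_q$ gives one with $h^0\geq A(q)-(qb-m)$. One of these two attains the bound.
\end{proof}

\begin{corollary}\label{coro:exactterms}
Let $k\geq0$ and $0\leq c\leq\min\{k,b-1\}$. Every rank one torsion-free sheaf $L$ on $C$ with $h^0(L)\geq h^0(\OO_C(k))-c$ has degree at least $kab-c$. In particular, if $C$ is smooth and $r=h^0(\OO_C(k))-c-1\geq1$, then
\[
d_r(C)=kab-c.
\]
\end{corollary}

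\begin{proof}
A multiple of $a$ belongs to $\Sigma$ exactly when it is non-negative. Thus $\varphi(ia)-\varphi(ia-1)$ equals $1$ for $0\leq i<b$ and equals $0$ otherwise. Summing over $i\leq k$ gives
\begin{equation}\label{eq:jump}
A(ka)-A(ka-1)=\min\{k+1,b\}.
\end{equation}
Hence $h^0(L)>A(ka-1)$, and Theorem \ref{theo:upperbound} shows that $h^1(L)\leq h^1(\OO_C(k))$. It follows that $\chi(L)\geq\chi(\OO_C(k))-c$, which is the first statement. For the second, subtract $c$ points from $\OO_C(k)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:introunique}]
By \eqref{eq:jump} we have $h^0(L)>A(ka-1)$. Theorem \ref{theo:upperbound} gives
\begin{equation}\label{eq:termwise}
h_L(j)\geq\varphi(ka+aj)=h_{\OO_C(k)}(j)\qquad\text{for all }j\geq1,
\end{equation}
and so $h^1(L)\leq h^1(\OO_C(k))$. By hypothesis, $h^0(L)\geq h^0(\OO_C(k))$ and $\chi(L)\leq\chi(\OO_C(k))$. These three inequalities must all be equalities. In particular $\deg L=kab$, and by \eqref{eq:sums} equality holds in \eqref{eq:termwise} for every $j\geq1$. Consequently $h^1(L(j))=h^1(\OO_C(k+j))$ for every $j\geq0$.

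Take $j=a+b-4-k$, so that $\OO_C(k+j)\cong\omega_C$. Then $h^1(L(j))=1$, and Serre duality gives a non-zero map $L(j)\to\omega_C$. This map is injective because $L$ is torsion-free of rank one. The two sheaves have the same Euler characteristic, so it is an isomorphism. Thus $L\cong\OO_C(k)$.
\end{proof}

\begin{example}
Let $C$ be a smooth complete intersection of two quartics, so that $C$ has genus $33$. Here $\Sigma=\{0,3,4,6,7,8,\ldots\}$, and the values $A(0),\ldots,A(8)$ are $1,1,1,2,4,4,5,7,10$. The terms $d_1(C),\ldots,d_9(C)$ are therefore bounded below by
\[
12,\ 15,\ 16,\ 24,\ 27,\ 28,\ 30,\ 31,\ 32.
\]
All nine bounds are attained on the curve $C_{16,4}$. By Corollary \ref{coro:exactterms}, the bounds for $r=2,3,7,8,9$ are attained on every $C$.
\end{example}

\begin{remark}
In the proof of Theorem \ref{theo:upperbound}, the characteristic enters only through Theorem \ref{theo:laudal}. That result is not needed for a complete intersection, whose generic plane section is again a complete intersection of type $(a,b)$. The identities \eqref{eq:cinumbers} are numerical. Thus the inequality in Theorem \ref{theo:introci}, as well as Theorem \ref{theo:introunique} and Corollary \ref{coro:exactterms}, holds over an algebraically closed field of any characteristic.
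\end{remark}

\end{document}
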